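\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cN}{\mathcal{N}}
\DeclareMathOperator{\wdeg}{wdeg}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}

\title{A Polynomial Bound in Hilbert's Irreducibility Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Hilbert's irreducibility theorem over $\Q$ holds with bounds that are polynomial in the degree and in the bit-size of the coefficients. Let $f\in\Z[T,Y]$ be irreducible over $\Q(T)$, with degree at most $d$ in each variable and coefficients of total absolute value $H$. We show that $f(t,Y)$ is irreducible over $\Q$ for all but $O\bigl(d^5\sqrt{(d^2+\log H)B}\bigr)$ integers $|t|\le B$. In particular, it is irreducible for some positive integer $t=O(d^{10}(d^2+\log H))$. This settles an open question stated by D\`ebes and Walkowiak (2008). To our knowledge, the earlier bounds either were exponential in the degree in $Y$ (Walkowiak, 2005, and later refinements) or needed a hypothesis on the Galois group.

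The proof carries to the integers an argument that Harsha, Kumar, Saptharishi and Sudan devised for the line-point low-degree test. One interpolates a low-degree ``explainer'', and one uses Newton iteration to glue local solutions along a pencil of lines. For us a pencil is a residue class modulo a prime. The new step is to treat the exponentially many possible factors as vectors of a single representation, of dimension less than $d$, so that they never have to be considered one at a time. A short bootstrapping argument extends the result to any number of parameters.
\end{abstract}

\tableofcontents

\section{Introduction}

The subject of this paper is the ``effective'' form of Hilbert's irreducibility theorem, and its dependence on the degree. We begin by explaining the question.

Let $f\in\Z[T,Y]$ have degree $n\ge1$ in $Y$ and be irreducible in $\Q(T)[Y]$. Call an integer $t$ \emph{good} for $f$ if $f(t,Y)$ has degree $n$ and is irreducible over $\Q$, and \emph{bad} otherwise. Hilbert~\cite{Hil92} proved that good integers exist. One would like to know how many integers $|t|\le B$ can be bad, and how far one has to search for a good one. The natural parameters are a bound $d$ on the degree in each variable and the sum $H(f)$ of the absolute values of the coefficients. The number of bits needed to write down $f$ is polynomial in $d$ and $\log H(f)$.

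For a fixed polynomial the answer is classical. There are $O_f(\sqrt B)$ bad integers (see \cite{Fri74,Ser97}), and $Y^2-T$ shows that this is tight. S.~D.~Cohen~\cite{Coh81} used the large sieve to obtain estimates that are uniform in the coefficients. Explicit bounds for the least good integer were given by Schinzel and Zannier~\cite{SZ95} and by D\`ebes~\cite{Deb96}. These bounds grow like a power of $H(f)$.

Walkowiak~\cite{Wal05} brought in the determinant method of Bombieri and Pila~\cite{BP89} and Heath-Brown~\cite{HB02}. He obtained a bound that is polynomial in $\log H(f)$ and in the degree in $T$, but exponential in $n$. D\`ebes and Walkowiak~\cite{DW08} then stated the following as an open question, with algorithmic applications in mind.
\begin{quote}
\emph{Is the least good positive integer bounded by a polynomial in $d$ and $\log H(f)$?}
\end{quote}
They proved a bound polynomial in $\log H(f)$ and $d^{\mathrm{Hi}(f)}$, where $\mathrm{Hi}(f)$ is a group-theoretic invariant that is bounded for many classes of polynomials. Paredes and Sasyk~\cite{PS24} and Cluckers, D\`ebes, Hendel, Nguyen and Vermeulen~\cite{CDHNV25} later sharpened the counting bounds and extended them to global fields and to several parameters. To our knowledge, every bound available for general $f$ still contains a factor exponential in $n$.

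The situation is different for the \emph{geometric} form of the theorem, in which a polynomial is restricted to a plane and two variables remain. There, polynomial bounds have long been known~\cite{Kal95,Lec07}. They underlie both multivariate factoring and the low-degree test of Arora and Sudan~\cite{AS03}. Harsha, Kumar, Saptharishi and Sudan~\cite{HKSS24} replaced the use of this theorem in low-degree testing by a direct argument, whose degree bounds are linear.

Our main result (Theorem~\ref{thm:main}) brings their argument to the arithmetic setting and answers the question above in the affirmative.

\subsection{Technical Contributions}

A factor of $f(t,Y)$ corresponds to a subset of the $n$ roots. The usual approach attaches an auxiliary curve to each subset, and counts the integer points on each curve. This is exponential for two reasons: there are $2^n$ subsets, and a single curve can have degree $\binom{n}{\lfloor n/2\rfloor}$.

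The pencil lemma of \cite[Lemma~3.1]{HKSS24} suggests how to avoid the auxiliary curves. Take many lines through a point at which the discriminant does not vanish. By uniqueness in Newton iteration, a root found along any of these lines is the restriction of one of a few power series. Only the degree of the original polynomial enters the rest of the argument. An integer $t$ can be viewed as a line in the ``arithmetic plane'' $\operatorname{Spec}\Z[T]$, and the integers $t\equiv a\pmod p$ then form a pencil through the point $(p,T-a)$. The same uniqueness holds for this pencil.

The number of subsets remains an obstacle. The authors of \cite{HKSS24} need only linear factors, so they can apply the pigeonhole principle to the roots. G.~Cohen and Goldgraber~\cite{CG26} treat general factors in the geometric setting by a union bound over subsets, which is affordable because their sample space is exponentially large. We have only polynomially many integers, and each may use a different subset.

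We therefore keep track only of the \emph{linear span} of the indicator vectors of the subsets. The main observation is that, on a typical pencil, these vectors are confined to about half of the available dimensions. This is enough to interpolate an explainer of degree about $\sqrt B$ through all the bad integers at once.

Several ingredients come from elsewhere. Viewing factors as $0/1$ vectors subject to linear conditions is the basis of the factoring algorithms of van Hoeij~\cite{vH02} and Lecerf~\cite{Lec07}. Collecting divisibility from many primes is the idea of Gallagher's larger sieve~\cite{Gal71} and of Salberger's global determinant method~\cite{Sal23}. Our zero estimate is an easy relative of Shidlovskii's lemma~\cite{Shi89}, and differential equations were applied to Hilbert's theorem in~\cite{Deb86}. We control the primes of bad reduction by the method of Ruppert~\cite{Rup99} and Gao~\cite{Gao03}.

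\subsection{Our results}

Throughout, $d\ge2$, logarithms are natural, and implied constants are absolute.

\begin{theorem}[Bivariate irreducibility theorem]\label{thm:main}
Let $f\in\Z[T,Y]$ have degree at most $d$ in each variable and be irreducible in $\Q(T)[Y]$. Let $H=H(f)$. For every $B\ge1$, the number of integers $|t|\le B$ that are bad for $f$ is
\[
O\Bigl(d^5\sqrt{(d^2+\log H)\,B}\Bigr).
\]
\end{theorem}

\begin{corollary}[The least good integer]\label{cor:least}
Let $f_1,\dots,f_k$ be as in Theorem~\ref{thm:main}, with $H(f_i)\le H$ for all $i$. Then some positive integer $t=O\bigl(k^2d^{10}(d^2+\log H)\bigr)$ is good for all of them.
\end{corollary}

Thus the irreducibility of $f$ is witnessed by one univariate specialization, at an integer with $O(\log d+\log\log 3H)$ bits. The witness can be found in deterministic polynomial time by testing $t=1,2,\dots$ with the algorithm of~\cite{LLL82}. The exponent of $B$ in Theorem~\ref{thm:main} is optimal. We have not tried to optimize the exponent of $d$.

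Good and bad points of $\Z^r$ are defined in the same way when there are $r$ parameters.

\begin{theorem}[Multivariate irreducibility theorem]\label{thm:multi}
Let $f\in\Z[T_1,\dots,T_r,Y]$ have total degree at most $d$ and be irreducible in $\Q(T_1,\dots,T_r)[Y]$. Let $H=H(f)$.
\begin{enumerate}
\item There is a good point whose coordinates are positive integers of size $O(d^{10}(d^2+\log H))$.
\item For every integer $B\ge2$, a uniformly random point of $\{1,\dots,B\}^r$ is bad with probability
\[
O\Bigl(r\,d^5\sqrt{(d^2+\log H+d\log B)/B}\Bigr).
\]
\end{enumerate}
\end{theorem}

We also obtain a polynomial bound for preserving the Galois group when that group is $S_n$ (Corollary~\ref{cor:sym}).

\subsection{Proof overview}

As in \cite{HKSS24}, we first treat two variables and then bootstrap.

\subsubsection{The bivariate theorem}

Assume that $f$ is monic in $Y$, with roots $y_1,\dots,y_n$ and Galois group $G$ over $\Q(T)$.

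\begin{enumerate}
\item \textbf{Turn factors into vectors.} A bad integer $t$ gives a nonzero vector $u_t\in\Z^n$, the centred indicator of the roots of a factor. If there are many bad integers, we can find a $G$-stable subspace $V$ that contains many of the $u_t$, while each proper $G$-stable subspace of $V$ misses many of these.
\item \textbf{Find an explainer.} We interpolate a polynomial $s(T,Y)$, of degree $D$ about $\sqrt B$ in $T$. Whenever $u_t\in V$, the algebraic function $\sum_i u_{t,i}\,s(T,y_i)$ vanishes to order at least $n$ at $t$. We also arrange that $\sum_i u_i\,s(T,y_i)\ne0$ for some $u\in V$.
\item \textbf{Pass from local vanishing to a global relation.} All these functions satisfy one linear differential equation of order at most $n$, which has roughly $nD$ singular points. If $t$ is not a singular point, the function attached to $t$ must vanish identically.
\item \textbf{Conclude.} The vectors giving the zero function form a proper $G$-stable subspace of $V$, and it misses only about $nD$ of the $u_t$. This contradicts the choice of $V$.
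\end{enumerate}

\paragraph{Why the explainer exists.} The linear system in the second step has $N=D\dim V$ unknowns and may have far more equations. We show that all its $N\times N$ minors vanish. Each minor is an integer of size at most about $B^{ND/2}$.

On a pencil $t\equiv a\pmod p$, Newton iteration labels the roots consistently. With this labelling, every $u_t$ is fixed by the same Frobenius element $\sigma$. If the fixed space $V^\sigma$ has dimension $c$, then $k$ equations from the pencil contribute about $k^2/2c$ factors of $p$ to the minor (Lemma~\ref{lem:pencil}). Now $c\le\frac12(\dim V+\tr(\sigma|V))$, and by Weil's theorem the trace is small on average over $a$. This already holds for primes polynomial in $d$, because the error term involves $\dim V$ and not $|G|$.

Summing over the pencils gives about $ND/p$ factors of $p$. The primes up to $x$ therefore produce a divisor of size about $x^{ND}$, and the minor is zero once $x$ is somewhat larger than $\sqrt B$.

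\subsubsection{Bootstrapping to more parameters}

Consider a good point with the smallest sum of coordinates. Each of its coordinates is the least good integer for a bivariate polynomial, whose coefficients involve the other coordinates. Since Corollary~\ref{cor:least} depends only logarithmically on the coefficients, the largest coordinate is bounded in terms of its own logarithm, and so is small. Once small good points are available, we can specialize the parameters one at a time.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} sets up notation and tools. Section~\ref{sec:local} contains the two main lemmas. Theorem~\ref{thm:main} and its consequences are proved in Section~\ref{sec:bivariate}, and Theorem~\ref{thm:multi} in Section~\ref{sec:multi}. The appendices prove two estimates stated in Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\paragraph{Notation.} The \emph{weighted degree} of $T^iY^b$ is $i+db$, and $\wdeg s$ is the largest weighted degree of a monomial of $s$. Subscripts $T$ and $Y$ denote partial derivatives. Except in Section~\ref{sec:multi}, we fix $f$, $H$ and $B$ as in Theorem~\ref{thm:main}. We assume $n=\deg_Yf\ge2$, since for $n=1$ at most $d$ integers are bad.

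\subsection*{The monic model}

Write $f=\sum_{i=0}^n f_i(T)Y^{n-i}$, and put
\[
F=f_0^{\,n-1}f(T,Y/f_0)=Y^n+\sum_{i=1}^n f_if_0^{\,i-1}Y^{n-i}.
\]
Then $F$ is irreducible over $\Q(T)$ and $\wdeg F=dn$. If $f_0(t)\neq0$, then $t$ is good for $f$ exactly when it is good for $F$. The coefficient of $Y^{n-i}$ in $F$ has degree at most $di$, and its own coefficients have total absolute value at most $H^i$. Hence, for every $\beta\ge1$ and every complex $z$ with $|z|\le\beta$,
\begin{equation}\label{eq:roots}
\text{each root of $F(z,Y)$ has absolute value at most }2H\beta^d.
\end{equation}
Let $y_1,\dots,y_n$ be the roots of $F$ in an algebraic closure of $\Qbar(T)$, and let
\[
\Delta=\prod_{i\ne k}(y_i-y_k)\in\Z[T]\setminus\{0\}.
\]
By \eqref{eq:roots}, $\deg\Delta\le dn(n-1)\le d^3$, and each coefficient of $\Delta$ is at most $(4H)^{n^2}$ in absolute value.

\subsection*{The Galois group}

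Let $L=\Q(T,y_1,\dots,y_n)$, $R=\Z[T,y_1,\dots,y_n]$ and $G=\operatorname{Gal}(L/\Q(T))\le S_n$. The ring $R$ is integral over $\Z[T]$, and $R^G=\Z[T]$. Consequently, $G$ acts transitively on the primes of $R$ above any given prime of $\Z[T]$.

The group $G$ acts on $\Q^n$ by permuting coordinates. A \emph{subrepresentation} is a $G$-stable $\Q$-subspace. For $u\in\Q^n$ and $s\in\Q[T,Y]$, define
\[
\langle u,s\rangle=\sum_{i=1}^n u_i\,s(T,y_i)\in L,
\qquad
s^\perp=\{u\in\Q^n:\langle u,s\rangle=0\}.
\]
Since $\sigma\langle u,s\rangle=\langle\sigma u,s\rangle$ for $\sigma\in G$, the space $s^\perp$ is a subrepresentation.

Let $F=F_1\cdots F_\nu$ be the factorization of $F$ into irreducible polynomials of $\Qbar[T,Y]$ that are monic in $Y$. The factors are conjugate over $\Q$. Let $O_l$ be the set of indices of the roots of $F_l$. These sets have size $n/\nu$ and are permuted by $G$. So
\[
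V_0=\Bigl\{u\in\Q^n:\sum_{i\in O_l}u_i=0\text{ for }l=1,\dots,\nu\Bigr\}
\]
is a subrepresentation.

\subsection*{Power series roots}

We use Newton iteration in the following standard form.

\begin{lemma}[Newton iteration]\label{lem:newton}
Let $\cO$ be an integral domain of characteristic zero, and let $a\in\Z$. Suppose that $F(a,Y)$ splits over $\cO$ and that $\Delta(a)$ is a unit of $\cO$. Then each root of $F(a,Y)$ is the constant term of a unique root of $F$ in $\cO[[T-a]]$.
\end{lemma}

These $n$ power series generate a splitting field of $F$ over $\Q(T)$. We always number them $\phi_1,\dots,\phi_n$ so that $y_i\mapsto\phi_i$ extends to an embedding of $L$ that fixes $T$.

The next lemma lets us differentiate along all the roots simultaneously without introducing denominators. It is proved in Appendix~\ref{app:theta}.

\begin{lemma}[Differentiating along the roots]\label{lem:theta}
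There is a polynomial $\Gamma\in\Z[T,Y]$ such that the derivation $\theta=\Delta\,\partial_T+\Gamma\,\partial_Y$ of $\Z[T,Y]$ has the following properties.
\begin{enumerate}
\item For every power series root $\phi$ as in Lemma~\ref{lem:newton}, $(\theta s)(T,\phi)=\Delta\cdot\frac{d}{dT}\,s(T,\phi)$.
\item $\wdeg(\theta s)\le\wdeg s+d^3$.
\item Let $D\ge1$, $0\le i<D$ and $0\le b,j<n$. If $|t|\le B$ and $F(t,\alpha)=0$, then
\[
\bigl|\theta^j(T^iY^b)(t,\alpha)\bigr|\le B^i\exp\bigl(O(d^3\log 2H+d^4\log B+d\log D)\bigr).
\]
\end{enumerate}
\end{lemma}

In view of the first item, we also write $\theta$ for the operator $\Delta\frac{d}{dT}$ on power series.

\subsection*{Frobenius elements}

Let $p$ be a prime, and let $a$ be an integer with $p\nmid\Delta(a)$. A \emph{Frobenius element at $(p,a)$} is an element $\sigma\in G$ such that, for some ring homomorphism $\eta\colon R\to\overline{\F}_p$ with $\eta(T)=a$,
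\[
\eta(\sigma y_i)=\eta(y_i)^p\quad\text{for all }i.
\]
Such an element exists and is unique up to conjugacy in $G$. We denote one by $\sigma_{p,a}$. For a subrepresentation $V$, we write $V^\sigma$ for the subspace fixed by $\sigma$.

The following consequence of Weil's theorem is proved in Appendix~\ref{app:primes}.

\begin{lemma}[Frobenius fixes at most about half]\label{lem:half}
There is a positive integer $\cN$ with $\log\cN=O(d^4\log2H)$ such that the following holds for every prime $p>n$ not dividing $\cN$. The polynomial $\Delta$ is nonzero modulo $p$, and every subrepresentation $V\subseteq V_0$ satisfies
\[
\sum_{\substack{a\bmod p\\ p\nmid\Delta(a)}}\dim V^{\sigma_{p,a}}\le\frac{\dim V}{2}\bigl(p+d^3\sqrt p\bigr).
\]
\end{lemma}

\section{Factors at specializations to global relations}\label{sec:local}

Let $S$ be the set of bad integers $|t|\le B$ with $f_0(t)\Delta(t)\ne0$. For each $t\in S$, fix a monic factor $g_t\in\Z[Y]$ of $F(t,Y)$ with $0<\deg g_t<n$.

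\begin{definition}[Factor vectors]
For $t\in S$ and a root $\alpha$ of $F(t,Y)$, put
\[
u_t(\alpha)=\begin{cases}n-\deg g_t&\text{if }g_t(\alpha)=0,\\-\deg g_t&\text{otherwise.}\end{cases}
\]
A \emph{labelling at $t$} is a ring homomorphism $\eta$ from $R$ to a field of characteristic zero with $\eta(T)=t$. It gives a nonzero vector $u_t^\eta=\bigl(u_t(\eta(y_i))\bigr)_{i\le n}\in\Z^n$. For a subrepresentation $V$, let
\[
S(V)=\{t\in S:u_t^\eta\in V\}.
\]
\end{definition}

The vector $u_t^\eta$ depends only on the kernel of $\eta$, which is a prime of $R$ above $(T-t)$. Changing the labelling therefore moves it by an element of $G$. So $S(V)$ does not depend on the labellings used.

\begin{lemma}\label{lem:V0}
$S(\{0\})=\emptyset$ and $S(V_0)=S$.
\end{lemma}
\begin{proof}
The first claim holds because factor vectors are nonzero. For the second, use a labelling $\eta$ that is the restriction of a $\Qbar$-algebra homomorphism $\Qbar[T,y_1,\dots,y_n]\to\Qbar$. The number of $i\in O_l$ with $g_t(\eta(y_i))=0$ is the degree of $\gcd(g_t,F_l(t,Y))$. The $F_l$ are conjugate over $\Q$ and $g_t$ is rational, so this number is the same for all $l$, and equals $(\deg g_t)/\nu$. The sum of $u_t^\eta$ over $O_l$ is thus $n(\deg g_t)/\nu-(n/\nu)\deg g_t=0$.
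\end{proof}

For $t\in S$ and $0\le j<n$, define the linear functional
\[
\lambda_{t,j}(s)=\sum_{\alpha:\,F(t,\alpha)=0}u_t(\alpha)\,(\theta^js)(t,\alpha).
\]
This is an integer combination of a sum over the roots of $g_t$ and a sum over the roots of $F(t,Y)$. Hence it is an integer for $s\in\Z[T,Y]$, and it may be computed in any field of characteristic zero that contains the roots.

For an integer $D\ge1$ and a set $J\subseteq\{0,\dots,n-1\}$, let $\cA_{D,J}$ be the $\Z$-span of the monomials $T^iY^b$ with $0\le i<D$ and $b\in J$. The \emph{row} of $(t,j)$ is the vector of values of $\lambda_{t,j}$ on these $D|J|$ monomials.

\subsection{Factors along a pencil}

Our main technical lemma says that rows from one residue class are close to being linearly dependent, in the $p$-adic sense.

\begin{lemma}[Pencil lemma]\label{lem:pencil}
Let $V$ be a nonzero subrepresentation, and let $|J|=\dim V$. Let $p$ be a prime and $a$ an integer. Put
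\[
c=\begin{cases}\dim V^{\sigma_{p,a}}&\text{if }p\nmid\Delta(a),\\ \dim V&\text{otherwise.}\end{cases}
\]
Take $k\ge1$ rows $(t,j)$, all with $t\in S(V)$ and $t\equiv a\pmod p$. Then $c\ge1$, and every $k\times k$ minor $M$ of these rows satisfies
\[
\ord_pM\ge\frac{k^2}{2c}-kn.
\]
\end{lemma}

\begin{proof}
We will find a finite unramified extension $\cO$ of $\Z_p$ and vectors $w_{i,l}\in\cO^{D|J|}$, for $i\ge0$ and $1\le l\le c$, such that each of the $k$ rows has the form
\begin{equation}\label{eq:expansion}
\sum_{i\ge0}\sum_{l=1}^c\gamma_{i,l}\,w_{i,l},
\qquad\gamma_{i,l}\in\Z,\quad\ord_p\gamma_{i,l}\ge i-n+1.
\end{equation}
The coefficients may depend on the row, but the vectors do not.

This implies the bound. Expand the minor by multilinearity. A nonzero term uses $k$ distinct vectors $w_{i,l}$, and at most $c$ of them share any one value of $i$. The valuation of such a term is therefore at least
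\[
\sum_{e=0}^{k-1}\bigl(\lfloor e/c\rfloor-n+1\bigr)\ge\frac{k^2}{2c}-k-k(n-1)=\frac{k^2}{2c}-kn.
\]

\emph{The case $p\nmid\Delta(a)$.} Choose $\cO$ so that $F(a,Y)$ splits over its residue field. By Hensel's lemma it splits over $\cO$. Lemma~\ref{lem:newton} now gives roots $\phi_1,\dots,\phi_n\in\cO[[T-a]]$.

The Frobenius automorphism $\varphi$ of $\cO$, applied to coefficients, fixes $F$. It therefore permutes the $\phi_i$ and induces an element $\sigma\in G$. Reducing modulo $(p,T-a)$ shows that $\sigma$ is a Frobenius element at $(p,a)$, so $\dim V^\sigma=c$.

Let $t\in S(V)$ with $t\equiv a\pmod p$. Every series in $\cO[[T-a]]$ converges at $t$, so $y_i\mapsto\phi_i(t)$ is a labelling at $t$. Let $u\in V$ be the factor vector in this labelling. We have $\varphi(\phi_i(t))=\phi_{\sigma(i)}(t)$, and $\varphi$ fixes the coefficients of $g_t$. Hence $\sigma$ preserves the set $\{i:g_t(\phi_i(t))=0\}$, and so
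\[
0\ne u\in V^\sigma\cap\Z^n.
\]
In particular $c\ge1$. Fix a basis $e_1,\dots,e_c$ of the lattice $V^\sigma\cap\Z^n$, independent of $t$, and write $u=\sum_lm_le_l$ with $m_l\in\Z$. Define linear maps $w_{i,l}\colon\cA_{D,J}\to\cO$ by
\[
\sum_{h=1}^n(e_l)_h\,s(T,\phi_h)=\sum_{i\ge0}w_{i,l}(s)\,(T-a)^i.
\]
By Lemma~\ref{lem:theta}(1),
\[
\lambda_{t,j}(s)=\sum_{i\ge0}\sum_{l=1}^c m_l\cdot\bigl(\theta^j(T-a)^i\bigr)\big|_{T=t}\cdot w_{i,l}(s).
\]
For $i\ge j$, the polynomial $\theta^j(T-a)^i$ is divisible by $(T-a)^{i-j}$ in $\Z[T]$. Since $p\mid t-a$ and $j\le n-1$, this gives \eqref{eq:expansion}.

\emph{The case $p\mid\Delta(a)$.} Here $c=|J|$, and we take $\cO=\Z_p$. The polynomials $(T-a)^iY^b$ with $i<D$ and $b\in J$ form a $\Z$-basis of $\cA_{D,J}$. Let $w_{i,b}$ be the dual basis, with $w_{i,b}=0$ for $i\ge D$. The coefficient of $w_{i,b}$ in the row $(t,j)$ is the integer $\lambda_{t,j}((T-a)^iY^b)$. For $i\ge j$ we can write $\theta^j((T-a)^iY^b)=(T-a)^{i-j}s'$ with $s'\in\Z[T,Y]$. The coefficient is then $(t-a)^{i-j}\lambda_{t,0}(s')$, which again gives \eqref{eq:expansion}.
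\end{proof}

\subsection{From local vanishing to a global relation}

\begin{lemma}[Zero estimate]\label{lem:zero}
Let $s\in\cA_{D,J}$ be nonzero. For all but at most $n(D+d^4)$ integers $t\in S$, the following holds: if $\lambda_{t,j}(s)=0$ for all $0\le j<n$, then $t\in S(s^\perp)$.
\end{lemma}

\begin{proof}
Consider the images of $s,\theta s,\theta^2s,\dots$ in the $n$-dimensional $\Q(T)$-space $\Q(T)[Y]/(F)$. Let $e$ be least such that $\theta^es$ lies in the span of the earlier ones. Then $1\le e\le n$.

For $j<n$, Lemma~\ref{lem:theta}(2) gives $\wdeg\theta^js\le D+d^2+jd^3\le D+d^4$. Reduction modulo $F$ does not increase weighted degree. So the coordinates of $\theta^js$ in the basis $1,Y,\dots,Y^{n-1}$ are polynomials in $T$ of degree at most $D+d^4$. By Cramer's rule, there are $W,W_0,\dots,W_{e-1}\in\Q[T]$ with $W\ne0$ and $\deg W\le n(D+d^4)$ such that
\begin{equation}\label{eq:ode}
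W\,\theta^es\equiv\sum_{j<e}W_j\,\theta^js\pmod F.
\end{equation}

Suppose that $t\in S$ satisfies $W(t)\ne0$ and $\lambda_{t,j}(s)=0$ for all $j<n$. Let $\phi_1,\dots,\phi_n\in\Qbar[[T-t]]$ be the roots given by Lemma~\ref{lem:newton}. Let $u$ be the factor vector for the labelling $y_i\mapsto\phi_i(t)$, and put
\[
Z=\sum_iu_i\,s(T,\phi_i).
\]
This is the image of $\langle u,s\rangle$ under an embedding of $L$, so it is enough to show that $Z=0$.

By Lemma~\ref{lem:theta}(1), we have $(\theta^jZ)(t)=\lambda_{t,j}(s)=0$ for $j<n$, and \eqref{eq:ode} gives $W\theta^eZ=\sum_{j<e}W_j\theta^jZ$. Since $\Delta(t)\ne0$, applying $\theta$ to a nonzero series that vanishes at $t$ lowers its order by exactly one. If $Z$ were nonzero, its order $m$ would thus satisfy $m\ge n\ge e$. The left side of the differential equation would have order exactly $m-e$, and the right side would have order at least $m-e+1$. This is impossible.
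\end{proof}

\section{The bivariate irreducibility theorem}\label{sec:bivariate}

We now prove Theorem~\ref{thm:main}. Put
\[
x_0=d^6+d^4\log2H.
\]
The first step is to construct the explainer.

\begin{theorem}[Interpolation]\label{thm:interp}
Suppose that $B\ge x_0$. There is a positive integer $D=O(d\sqrt{x_0B})$ with the following property. For every nonzero subrepresentation $V\subseteq V_0$ and every $J\subseteq\{0,\dots,n-1\}$ of size $\dim V$, there is a nonzero $s\in\cA_{D,J}$ such that
\[
\lambda_{t,j}(s)=0\qquad\text{for all $t\in S(V)$ and $0\le j<n$.}
\]
\end{theorem}

\begin{proof}
Let $C\ge1$ be an absolute constant, to be chosen at the end. None of the implied constants in the estimates below depends on $C$. Set
\[
x=\bigl\lceil C\sqrt{x_0B}\,\bigr\rceil,\qquad D=dx,\qquad v=\dim V,\qquad N=Dv.
\]
Note that $x\ge x_0$. If no such $s$ exists, then there are $N$ rows $(t,j)$, with $t\in S(V)$, whose determinant $M$ is a nonzero integer. We bound $|M|$ from above and from below.

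\paragraph{The upper bound.} Each entry is a sum of $n$ terms, with weights $|u_t(\alpha)|\le n$, and Lemma~\ref{lem:theta}(3) applies to each term. The exponents of $T$ in the $N$ monomials add up to at most $ND/2$. Expanding the determinant gives
\[
\log|M|\le\frac{ND}{2}\log B+N\log N+N\cdot O(d^3\log2H+d^4\log B+d\log D).
\]
We have $D\ge dx_0$ and $D\ge d^4\sqrt B$. So each of $\log N$, $d^3\log2H$, $d^4\log B$ and $d\log D$ is $O(D)$, and
\begin{equation}\label{eq:upper}
\frac{\log|M|}{ND}\le\frac12\log B+O(1).
\end{equation}

\paragraph{The contribution of one prime.} Fix a prime $p$. For each residue class $a$ modulo $p$, let $k_a$ be the number of chosen rows with $t\equiv a$, and let $c_a$ be the number $c$ of Lemma~\ref{lem:pencil}. Apply that lemma to each class, and use the Laplace expansion along these groups of rows. Together with the Cauchy--Schwarz inequality, this gives
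\[
\ord_pM\ge\sum_{a:\,k_a>0}\Bigl(\frac{k_a^2}{2c_a}-k_an\Bigr)\ge\frac{N^2}{2\sum_ac_a}-Nn.
\]
For every prime, $\sum_ac_a\le vp$. If $p>x_0$ and $p\nmid\cN$, then $\Delta$ has at most $d^3$ zeros modulo $p$, and Lemma~\ref{lem:half} gives the better bound
\[
\sum_ac_a\le\frac v2\bigl(p+d^3\sqrt p\bigr)+vd^3\le\frac{vp}{2}\Bigl(1+\frac{3d^3}{\sqrt p}\Bigr).
\]
Therefore
\[
\frac{\ord_pM}{ND}\ge\omega_p-\frac nD,
\qquad\text{where}\qquad
\omega_p=\begin{cases}p^{-1}-3d^3p^{-3/2}&\text{if $p>x_0$ and $p\nmid\cN$,}\\(2p)^{-1}&\text{otherwise.}\end{cases}
\]

\paragraph{The lower bound.} Multiply by $\log p$ and sum over $p\le x$. Chebyshev's bound $\sum_{p\le z}\log p=O(z)$ and partial summation give
\[
\frac nD\sum_{p\le x}\log p=O(1),
\qquad
d^3\sum_{p>x_0}\frac{\log p}{p^{3/2}}=O\Bigl(\frac{d^3}{\sqrt{x_0}}\Bigr)=O(1).
\]
The large primes dividing $\cN$ cost little, since
\[
\sum_{p>x_0,\ p\mid\cN}\frac{\log p}{p}\le\frac{\log\cN}{x_0}=O(1).
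\]
Mertens' estimate $\sum_{p\le z}(\log p)/p=\log z+O(1)$ now yields
\begin{equation}\label{eq:lower}
\frac{\log|M|}{ND}\ge\frac12\log x_0+(\log x-\log x_0)-O(1)\ge\frac12\log B+\log C-O(1).
\end{equation}
For a large enough $C$, this contradicts \eqref{eq:upper}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We have $x_0=O(d^4(d^2+\log H))$, so it suffices to show that there are $O(d^3\sqrt{x_0B})$ bad integers. If $B<x_0$, there are only $2\lfloor B\rfloor+1\le3\sqrt{x_0B}$ integers to consider. Assume then that $B\ge x_0$. Take $D$ from Theorem~\ref{thm:interp}, and put $K=n(D+d^4)$. We claim that $|S|\le nK$.

Suppose not. By Lemma~\ref{lem:V0}, $|S(V_0)|>K\dim V_0$. Among the subrepresentations $V\subseteq V_0$ with $|S(V)|>K\dim V$, choose one of least dimension. It is nonzero, again by Lemma~\ref{lem:V0}. Every proper subrepresentation $V'\subsetneq V$ has $|S(V')|\le K(\dim V-1)$, and hence
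\begin{equation}\label{eq:minimal}
|S(V)\setminus S(V')|>K.
\end{equation}

The Vandermonde matrix $(y_i^b)$ is invertible over $L$. So the $L$-linear forms $u\mapsto\sum_iu_iy_i^b$, for $0\le b<n$, span the dual of $V\otimes_\Q L$. Choose $J$ so that the forms with $b\in J$ are a basis of this dual. Then $|J|=\dim V$. Moreover, for every nonzero $s\in\cA_{D,J}$, the form $u\mapsto\langle u,s\rangle$ is a nontrivial $\Q(T)$-combination of these basis elements. It therefore does not vanish on all of $V$.

Now take the explainer $s$ given by Theorem~\ref{thm:interp}. By the previous paragraph, $V'=V\cap s^\perp$ is a proper subrepresentation of $V$. By Lemma~\ref{lem:zero}, all but at most $K$ elements of $S(V)$ lie in $S(s^\perp)$, and so in $S(V')$. This contradicts \eqref{eq:minimal}, and the claim follows.

The bad integers outside $S$ are zeros of $f_0\Delta$. In total there are at most
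\[
n^2(D+d^4)+d+d^3=O\bigl(d^3\sqrt{x_0B}\bigr)
\]
bad integers.
\end{proof}

\subsection{Some consequences of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Corollary~\ref{cor:least}]
The number of integers in $\{1,\dots,B\}$ that are bad for some $f_i$ is $O\bigl(kd^5\sqrt{(d^2+\log H)B}\bigr)$. This is less than $B$ once $B$ is a large enough constant multiple of $k^2d^{10}(d^2+\log H)$.
\end{proof}

The next corollary uses a consequence of the classification of finite simple groups: the only $6$-transitive subgroups of $S_n$ are $A_n$ and $S_n$ (see~\cite{Cam81}).

\begin{corollary}[Symmetric Galois group]\label{cor:sym}
Suppose that $G=S_n$. Then $f(t,Y)$ has degree $n$ and Galois group $S_n$ for all but $d^{O(1)}\sqrt{B\log2H}$ integers $|t|\le B$.
\end{corollary}

\begin{proof}
Let $\kappa=\min(n,6)$. For a $\kappa$-tuple $I=(i_1,\dots,i_\kappa)$ of distinct indices and an integer $m$, put $z_I=\sum_lm^ly_{i_l}$. Two different tuples give the same element for at most six values of $m$. So some positive $m\le6n^{12}$ makes all the $z_I$ distinct.

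The polynomial $P=\prod_I(Y-z_I)$ lies in $\Z[T,Y]$, and it is irreducible over $\Q(T)$ because $G$ is transitive on the tuples. The polynomial $Q=Y^2-(-1)^{n(n-1)/2}\Delta$ is also irreducible, because $G\not\le A_n$. By \eqref{eq:roots}, both have degree at most $d^7$ in each variable, and $\log H(P)$ and $\log H(Q)$ are $O(d^7\log2H)$. Apply Theorem~\ref{thm:main} to both.

If $f_0(t)\ne0$ and $t$ is good for $P$ and $Q$, then the Galois group of $f(t,Y)$ is $\kappa$-transitive and is not contained in $A_n$. So it is $S_n$.
\end{proof}

\begin{remark}[General Galois groups]
No such counting bound holds for the Galois groups of all separable polynomials. The polynomial $\prod_{i=1}^k(Y^2-T-i)$ has group $(\Z/2)^k$ over $\Q(T)$, and the logarithm of its height is $O(k\log k)$. Fix any $A$, let $B=k^A$, and let $k$ grow. By Dickman's theorem, a positive proportion of the integers up to $B$ have no prime factor above $k$. By averaging, for a positive proportion of $t\le B$, more than $\pi(k)$ of the numbers $t+1,\dots,t+k$ have this property. Some nonempty subproduct is then a square, and the group drops. (Compare~\cite{BPZ24}.) This is one reason to work with the span of the factor vectors, rather than to show that the whole group is preserved.
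\end{remark}

\section{Lifting to $r$ parameters}\label{sec:multi}

In this section $f$ is as in Theorem~\ref{thm:multi}, and $n=\deg_Yf$. We use the following consequence of Gauss's lemma. Suppose that $\mathbf a\in\Z^r$ is good for $f$, and substitute $a_i$ for $T_i$ for some of the indices $i$. The result has degree $n$ in $Y$ and is irreducible over the field generated by the remaining parameters. Indeed, a factorization into polynomials of positive degree in $Y$ would specialize to a factorization of $f(\mathbf a,Y)$.

\begin{proof}[Proof of Theorem~\ref{thm:multi}]
\emph{A small good point.} By the classical form of Hilbert's theorem, the good points have density one~\cite{Coh81}. In particular, some good point has positive coordinates. Among these, choose a point $\mathbf a$ with the least sum of coordinates. We may assume that $a_1$ is its largest coordinate.

The polynomial $g=f(T_1,a_2,\dots,a_r,Y)$ is irreducible over $\Q(T_1)$, and $H(g)\le Ha_1^d$. By minimality, $a_1$ is the least positive integer that is good for $g$. Corollary~\ref{cor:least} gives
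\[
a_1=O\bigl(d^{10}(d^2+\log H)+d^{11}\log a_1\bigr).
\]
An inequality $a\le\alpha+\beta\log a$, with $\alpha\ge0$ and $\beta\ge2$, implies $a=O(\alpha+\beta\log\beta)$. Since $d^{11}\log d\le d^{12}$, we obtain $a_1=O(d^{10}(d^2+\log H))$.

\emph{A random point.} Put $h=d^2+\log H+d\log B$, and choose $t_1,\dots,t_r$ one at a time. Suppose that
\[
f^{(i)}=f(t_1,\dots,t_{i-1},T_i,\dots,T_r,Y)
\]
has degree $n$ in $Y$ and is irreducible over $\Q(T_i,\dots,T_r)$. We have $H(f^{(i)})\le HB^d$. By the first part, $f^{(i)}$ has a good point $(a_i,\dots,a_r)$ with positive coordinates of size $O(d^{10}h)$.

The polynomial $g=f^{(i)}(T_i,a_{i+1},\dots,a_r,Y)$ therefore has degree $n$ in $Y$ and is irreducible over $\Q(T_i)$. Moreover,
\[
\log H(g)=O(h+d\log d+d\log h)=O(h),
\]
where we used $d\log h\le2d\sqrt h\le2h$. By Theorem~\ref{thm:main}, $t_i$ is good for $g$ except with probability $O(d^5\sqrt{h/B})$. In that case $(t_i,a_{i+1},\dots,a_r)$ is good for $f^{(i)}$, so $f^{(i+1)}$ again has degree $n$ and is irreducible. A union bound over the $r$ steps completes the proof.
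\end{proof}

\appendix

\section{Differentiating along the roots}\label{app:theta}

\begin{proof}[Proof of Lemma~\ref{lem:theta}]
Define
\[
\Gamma=(-1)^n\sum_{i=1}^nF_T(T,y_i)\prod_{\substack{k,l\ne i\\k\ne l}}(y_k-y_l)\prod_{k\ne i}(Y-y_k).
\]
This is a symmetric polynomial in the roots with coefficients in $\Z[T,Y]$, so $\Gamma\in\Z[T,Y]$. For each $i$,
\[
\Delta=(-1)^{n-1}F_Y(T,y_i)^2\prod_{\substack{k,l\ne i\\k\ne l}}(y_k-y_l).
\]
Hence $\Gamma(T,y_i)=-\Delta F_T(T,y_i)/F_Y(T,y_i)$. A power series root satisfies $F_T(T,\phi)+F_Y(T,\phi)\phi'=0$, so $\Gamma(T,\phi)=\Delta\phi'$. The chain rule gives the first item.

For $\beta\ge1$, put $\rho=2H\beta^d$, and let $\|\cdot\|$ be the supremum norm on the complex polydisc $|T|\le\beta$, $|Y|\le\rho$. By \eqref{eq:roots},
\[
\|F\|\le(2\rho)^n,\qquad\|\Delta\|\le(2\rho)^{n(n-1)}.
\]
Both radii are at least one. So Bernstein's inequality bounds the norm of either partial derivative of a polynomial $s$ by $(\wdeg s)\|s\|$. In particular $\|F_T\|\le dn(2\rho)^n$, and therefore
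\[
\|\Gamma\|\le dn^2(2\rho)^{n+(n-1)(n-2)+(n-1)}\le d^3(2\rho)^{n^2-n+1}.
\]
Letting $\beta\to\infty$ and using Cauchy's inequalities, we get $\wdeg\Gamma\le dn(n-1)+d$. Thus both $\Delta\,\partial_T$ and $\Gamma\,\partial_Y$ raise the weighted degree by at most $dn(n-1)\le d^3$. This is the second item.

For the third item, take $\beta=B$. For $j<n$, the polynomial $\theta^j(T^iY^b)$ has weighted degree at most $D+d^4$. So each application of $\theta$ multiplies the norm by at most $2d^3(D+d^4)(2\rho)^{d^2}$. The starting norm is at most $B^i\rho^d$, and there are fewer than $d$ applications. Hence
\[
\log\|\theta^j(T^iY^b)\|\le i\log B+O(d^3\log2\rho+d\log D).
\]
Finally, $\log2\rho=\log4H+d\log B$, and the point $(t,\alpha)$ lies in the polydisc by \eqref{eq:roots}.
\end{proof}

\section{Reduction modulo primes}\label{app:primes}

We use the Riemann hypothesis for curves, due to Weil~\cite{Wei48}, in the following form. It follows from the trace formula and the Euler characteristic formula for a tame sheaf (see~\cite[Chapter~2]{Kat88}). Only the first compactly supported cohomology group contributes, and its dimension is at most $e\dim V$.

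\begin{theorem}[Weil]\label{thm:weil}
Let $E/\F_p(T)$ be a finite Galois extension of degree prime to $p$. Suppose that it is unramified at the finite places not dividing a nonzero polynomial $\delta\in\F_p[T]$ of degree at most $e$. Let $V$ be a complex representation of its Galois group, in which no nonzero vector is fixed by the geometric subgroup $\operatorname{Gal}(E/E\cap\overline{\F}_p(T))$. Then
\[
\Bigl|\sum_{a\in\F_p,\ \delta(a)\ne0}\tr(\mathrm{Frob}_a\mid V)\Bigr|\le e\,(\dim V)\sqrt p.
\]
\end{theorem}

To apply this, we need the absolute factorization of $F$ to survive reduction. The proof of the next lemma is the argument of Ruppert~\cite{Rup99} and Gao~\cite{Gao03}, written with weighted degrees.

\begin{lemma}\label{lem:ruppert}
There is a positive integer $\cN$ with $\log\cN=O(d^4\log2H)$ such that the following holds for every prime $p\nmid\cN$. The polynomial $\Delta$ is nonzero modulo $p$, and $F$ has at most $\nu$ irreducible factors in $\overline{\F}_p[T,Y]$.
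\end{lemma}

\begin{proof}
Consider the equation $\partial_T(P/F)=\partial_Y(Q/F)$, that is,
\begin{equation}\label{eq:pde}
FP_T-PF_T-FQ_Y+QF_Y=0,
\end{equation}
in unknown polynomials $P$ and $Q$ of weighted degree less than $dn$. Such polynomials have degree less than $n$ in $Y$. The equation is a linear system with integer coefficients and at most $2dn^2$ unknowns. In each column of its matrix, the absolute values of the entries add up to at most $2dn\,H(F)\le2dn(n+1)H^n$.

Over $\Qbar$, the space of solutions has dimension at most $\nu$. To see this, write
\[
\frac PF=\sum_i\frac{\mu_i}{Y-y_i},\qquad\mu_i=\frac{P(T,y_i)}{F_Y(T,y_i)}.
\]
The residue of $\partial_T(P/F)$ at $Y=y_i$ is $d\mu_i/dT$, while a derivative in $Y$ has no residues. So each $\mu_i$ lies in $\Qbar$. The roots of $F_l$ are conjugate over $\Qbar(T)$, so $\mu_i$ is constant on each $O_l$. Hence $P$ lies in a space of dimension $\nu$. If $P=0$, then $Q/F$ does not depend on $Y$, which forces $Q=0$ because $\deg_YQ<n$.

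Choose a nonzero minor of the system, of size equal to its rank. Let $\cN$ be the absolute value of the product of this minor and a nonzero coefficient of $\Delta$. Then
\[
\log\cN\le2dn^2\log\bigl(2dn(n+1)H^n\bigr)+n^2\log4H=O(d^4\log2H).
\]

Let $p\nmid\cN$. Then $F$ is separable in $Y$ modulo $p$, and the solutions of \eqref{eq:pde} over $\overline{\F}_p$ form a space of dimension at most $\nu$. Each irreducible factor $\Phi$ of $F$ over $\overline{\F}_p$, taken monic in $Y$, gives a solution
\[
(P,Q)=\bigl((F/\Phi)\,\Phi_Y,\ (F/\Phi)\,\Phi_T\bigr).
\]
This $P$ is nonzero at the roots of $\Phi$ and zero at the other roots of $F$. So the solutions from different factors are linearly independent, and there are at most $\nu$ factors.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:half}]
Take $\cN$ from Lemma~\ref{lem:ruppert}, and let $p>n$ be a prime not dividing it. Let $\overline{\Z}$ be the ring of algebraic integers. Choose a prime $\mathfrak P$ of $\overline{\Z}[T,y_1,\dots,y_n]$ above the prime $(p)$ of $\Z[T]$, and write $\bar y_i$ for the image of $y_i$ modulo $\mathfrak P$. The $\bar y_i$ are distinct, because $\Delta$ is nonzero modulo $p$.

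The field $E=\F_p(T,\bar y_1,\dots,\bar y_n)$ is Galois over $\F_p(T)$. As a group of permutations of the indices, its Galois group is the decomposition group of $\mathfrak P\cap R$, which is a subgroup of $G$. Its order is prime to $p$, since $p>n$. The extension is unramified at the finite places not dividing $\Delta$. Its Frobenius element at a point $a\in\F_p$ with $\Delta(a)\ne0$ is a Frobenius element at $(p,a)$ in the sense of Section~\ref{sec:prelim}.

Each $F_l$ has coefficients in $\overline{\Z}$, since it is a monic factor of $F$. Its reduction is the polynomial $\prod_{i\in O_l}(Y-\bar y_i)\in\overline{\F}_p[T,Y]$. These $\nu$ polynomials multiply to $F$ modulo $p$, so by Lemma~\ref{lem:ruppert} they are all irreducible. The orbits of the geometric subgroup on the indices are therefore exactly $O_1,\dots,O_\nu$. A vector fixed by this subgroup is constant on each $O_l$. If it also lies in $V_0\otimes\mathbb C$, it is zero.

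Theorem~\ref{thm:weil} thus applies to $V\otimes\mathbb C$ with $e=d^3$, and gives
\[
\sum_{a:\ p\nmid\Delta(a)}\tr(\sigma_{p,a}\mid V)\le d^3(\dim V)\sqrt p.
\]
Finally, the eigenvalues of any $\sigma\in G$ are roots of unity, and so have real part at least $-1$. Hence $\tr(\sigma\mid V)\ge\dim V^\sigma-(\dim V-\dim V^\sigma)$, that is,
\[
\dim V^\sigma\le\tfrac12\bigl(\dim V+\tr(\sigma\mid V)\bigr).
\]
Summing this over the at most $p$ classes $a$ proves the lemma.
\end{proof}

\end{document}
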